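\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bignorm}[1]{\bigl\Vert#1\bigr\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\Edb}{\mathbb E}
\newcommand{\Tdb}{\mathbb T}
\renewcommand{\S}{\mathcal S}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{Variational inequalities for martingales and analytic operators on noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a semifinite von Neumann algebra and let $1<p<\infty$. We establish $q$-variation inequalities on $L^p(M)$ for martingales, for the ergodic averages of any positive absolute contraction $T$, and for the powers of $T$ when $T$ is analytic. These are noncommutative versions of theorems of L\'epingle, of Bourgain, and of Le Merdy and Xu. In each case the sequence lies within $O(\e)$, in maximal norm, of a sequence of total variation $O(\e^{1-q})$. For martingales the critical exponent is $q=\max\{2,p'\}$. We also prove converse theorems. In particular, a positive contraction $T$ on a commutative $L^p$-space satisfies $\norm{\sup_n\vert T^n(x)\vert}_p\lesssim\norm{x}_p$ if and only if some power of $T$ is analytic.
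\end{abstract}

\maketitle

\section{Introduction.}
Let $(\Omega,\mu)$ be a measure space and let $1<p<\infty$. The $q$-variation $V_q(t_n)$ of a scalar sequence is the supremum of $\bigl(\sum_i\vert t_{n_i}-t_{n_{i-1}}\vert^q\bigr)^{1/q}$ over all finite sequences $n_0<n_1<\cdots$. L\'epingle's Theorem \cite{Le} says that for $q>2$, any martingale $x_n=\E_n(x)$ satisfies
\begin{equation}\label{1Lep}
\bignorm{V_q(x_n)}_p\lesssim\norm{x}_p,\qquad x\in L^p(\Omega).
\end{equation}
This strengthens Doob's inequality and makes almost everywhere convergence quantitative. The same estimate holds for ergodic averages \cite{Bo,JKRW}. Le Merdy and Xu \cite{LX1} proved that a positive contraction $T$ of $L^p(\Omega)$ satisfies
\begin{equation}\label{1Max}
\Bignorm{\sup_{n\geq0}\vert T^n(x)\vert}_p\lesssim\norm{x}_p
\end{equation}
when it is analytic, that is, when $\sup_n n\norm{T^n-T^{n-1}}<\infty$. They then obtained (\ref{1Lep}) for $x_n=T^n(x)$ in \cite{LX2}.

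\bigskip
Now let $M$ be a semifinite von Neumann algebra. Maximal inequalities on $L^p(M)$ are well understood. They are known for martingales \cite{J}, for the averages $M_n(T)=\frac1{n+1}\sum_{k=0}^nT^k$ of a positive absolute contraction \cite{JX}, and for its powers in the analytic case \cite{LX1}. Later work treats operators with finite peripheral spectrum \cite{PaR} and the averages of positive contractions of a single $L^p(M)$ \cite{HRW,Ak}. By contrast, as far as we know, (\ref{1Lep}) has had no noncommutative counterpart, even for martingales and $p=2$. The closest results we are aware of, such as \cite{HLX}, bound square functions along a sequence $(n_i)$ fixed in advance. The classical proofs stop the sequence at its successive jumps, and these times depend on the point of $\Omega$.

In this paper we provide such a counterpart. For each of the three sequences
$$
x_n=\E_n(x),\qquad x_n=M_n(T)x,\qquad x_n=(n+1)^mT^n(T-I)^m(x),
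$$
with $x$ selfadjoint and $T$ analytic in the third case, we find a single $a\in L^p(M)$ with $\norm{a}_p\lesssim\norm{x}_p$ such that
\begin{equation}\label{1Var}
-a\,\leq\,\sum_i\lambda_i\,(x_{n_i}-x_{n_{i-1}})\,\leq\,a
\end{equation}
for all finite sequences $n_0<n_1<\cdots$ and all real $\lambda_i$ with $\sum_i\vert\lambda_i\vert^{q'}\leq1$. When $M$ is commutative, this is exactly (\ref{1Lep}). We deduce it from a stronger statement. For any $0<\e\leq1$ there is a sequence $(y_n)$, with $y_{-1}=0$, such that
\begin{equation}\label{1Jump}
\bignorm{(x_n-y_n)}_{L^p(M;\ell^\infty)}\lesssim\e\norm{x}_p,\qquad
\bignorm{(y_n-y_{n-1})}_{L^p(M;\ell^1)}\lesssim\e^{1-q}\norm{x}_p.
\end{equation}

For martingales, (\ref{1Jump}) holds with $q=2$ if $p\geq2$. If $p<2$, it holds for $q>p'$ and fails for $q<p'$, an obstruction which is absent from the commutative theory. The classical range $q>2$ reappears in a weak type $(1,1)$ inequality. These results are in Section 4.

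For the other two sequences, (\ref{1Jump}) holds whenever $q>\max\{p,p'\}$, and this bound is optimal for $p\leq2$. For $p>2$ we reach the optimal range $q>2$ when $I-T$ has a bounded $H^\infty$ functional calculus, as happens for trace preserving automorphisms. We do not discuss whether that assumption can be removed. These results are in Section 5. For $p<2$, we leave open the endpoint $q=p'$ in (\ref{1Jump}), and the validity of the weaker property (\ref{1Var}) for $2<q\leq p'$.

\bigskip
Section 6 shows that the variational inequality for $(T^n)$ forces $T$ to be analytic. It also settles, for positive contractions, the question raised at the beginning of \cite{LX1}: (\ref{1Max}) holds if and only if some power of $T$ is analytic. For convolution powers, necessary conditions of this kind go back to \cite{BJR,Lo}.

\bigskip
The idea of expressing variation through real interpolation, which underlies (\ref{1Jump}), comes from Pisier and Xu \cite{PX1}; see also \cite{MSZ}. Our main tool is Proposition \ref{3Main}, a square function estimate on the dual side which replaces stopping times. Its proof uses the Hessian of $Y\mapsto\tau(Y^r)$, in the spirit of \cite{BCL,RX}. The almost orthogonality argument of Section 5 is modelled on \cite{JSW}.

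Throughout, the constants implicit in $\lesssim$ never depend on $x$, on $\e$, or on the length of a finite sequence.

\section{Preliminaries.}
We fix a normal semifinite faithful trace $\tau$ on $M$ and write $L^p=L^p(M)$; see \cite{PX3} for background. The letter $r$ always denotes the conjugate exponent $p'$. For selfadjoint $x$ we write $\pm x\leq a$ for $-a\leq x\leq a$. This implies $\norm{x}_p\leq\norm{a}_p$. Moreover
\begin{equation}\label{2Pair}
\pm x\leq a\ \hbox{ and }\ \pm y\leq b\quad\Longrightarrow\quad\vert\tau(xy)\vert\leq\tau(ab),
\end{equation}
since $\tau((a-x)(b+y))+\tau((a+x)(b-y))\geq0$, and similarly with $-y$.

An absolute contraction is a contraction $T\colon M\to M$ which is also contractive for the $L^1$-norm. It acts on every $L^p$, and its adjoint $T^*$ for trace duality is again an absolute contraction. Analyticity of $T$ on $L^p$ does not depend on $1<p<\infty$ \cite[Lemma 5.1]{LX1}.

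Call a set $\mathcal F$ of positive absolute contractions \emph{dominated} if, for any $1<p<\infty$ and any positive $u\in L^p$, there is $b$ with $\norm{b}_p\lesssim\norm{u}_p$ such that $S(u)\leq b$ and $S^*(u)\leq b$ for all $S\in\mathcal F$. By duality we then have
\begin{equation}\label{2Dual}
\Bignorm{\sum_kS_k(e_k)}_p\lesssim\Bignorm{\sum_ke_k}_p
\end{equation}
for positive $e_k$ and any $S_k$ in $\mathcal F\cup\mathcal F^*$. We will use three known maximal theorems.
\begin{itemize}
\item[(M1)] The trace preserving conditional expectations $\E_n$ of a monotone filtration form a dominated set \cite{J}.
\item[(M2)] For any positive absolute contraction $T$, the set $\{M_n(T):n\geq0\}$ is dominated, with constants depending only on $p$ \cite{JX}.
\item[(M3)] If $T$ is also analytic and $m\geq0$, then for any selfadjoint $x\in L^p$ there is $a$ with $\norm{a}_p\lesssim\norm{x}_p$ and $\pm(n+1)^mT^n(T-I)^m(x)\leq a$ for all $n$ \cite[Thm. 5.2]{LX1}.
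\end{itemize}

\bigskip
From now on $x$ and $x_n$ are selfadjoint; the general case follows by taking real and imaginary parts. For $1\leq q<\infty$, let $\norm{(x_n)}_{p,q}$ be the infimum of all $K$ with the following property. For any $0<\e\leq1$ there are selfadjoint $y_n,a,c_n\in L^p$ such that, with $y_{-1}=0$,
\begin{equation}\label{2Def}
\begin{gathered}
\pm(x_n-y_n)\leq a,\qquad\pm(y_n-y_{n-1})\leq c_n\qquad(n\geq0),\\
\norm{a}_p\leq K\e,\qquad\Bignorm{\sum_nc_n}_p\leq K\e^{1-q}.
\end{gathered}
\end{equation}
This is the meaning of (\ref{1Jump}). Taking $\e=1$ shows that this norm dominates the maximal norm. Up to equivalence, it is the norm of the real interpolation space $(L^p(M;v_1),L^p(M;\ell^\infty))_{1-1/q,\infty}$, where $v_1$ denotes bounded variation. It therefore controls all real or complex interpolation norms of that couple with parameter $>1-1/q$. It also yields (\ref{1Var}).

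\begin{proposition}\label{2Var}
Assume that $\norm{(x_n)}_{p,q}<K$ and let $s>q$. There is a positive $a\in L^p$ with $\norm{a}_p\leq C_{q,s}K$ such that (\ref{1Var}) holds whenever $\sum_i\vert\lambda_i\vert^{s'}\leq1$. Consequently $V_s\bigl(\tau(x_nw)\bigr)\leq\tau(aw)$ for any positive $w\in L^r$.
\end{proposition}

\begin{proof}
Let $(y^j_n)_n$ be given by (\ref{2Def}) for $\e=2^{-j}$. Set $y^{-1}=0$ and $w^j=y^j-y^{j-1}$, so that $x_n=\sum_{j\geq0}w_n^j$. We have $\pm w^j_n\leq a_j$ with $\norm{a_j}_p\lesssim K2^{-j}$. The increments of $w^j$ have majorants whose sum $b_j$ satisfies $\norm{b_j}_p\lesssim K2^{j(q-1)}$. Let $\eta_j=2^{-jq/s'}$. Separating the indices with $\vert\lambda_i\vert\leq\eta_j$ from the others gives
$$
\pm\sum_i\lambda_i\bigl(w^j_{n_i}-w^j_{n_{i-1}}\bigr)\leq\eta_jb_j+2\eta_j^{1-s'}a_j.
$$
The right-hand side has norm $\lesssim K2^{-j(1-q/s)}$. Summing over $j$ defines $a$.
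\end{proof}

We work mostly with a dual description. Let $0<\e\leq1$. An \emph{$\e$-test} in $L^r$ is a finitely supported selfadjoint sequence $(g_n)_{n\geq0}$ for which there are $e_n,u\in L^r$ with
\begin{equation}\label{2Test}
\pm g_n\leq e_n,\qquad\sum_ne_n\leq u,\qquad\pm G_n\leq\e u,\qquad\norm{u}_r\leq1,
\end{equation}
where $G_n=\sum_{k\geq n}g_k$. We keep this notation whenever a test is given.

\begin{lemma}\label{2Duality}
Let $K_0$ be the supremum of $\e^{-1/q}\vert\sum_n\tau(x_ng_n)\vert$ over all $0<\e\leq1$ and all $\e$-tests. Then $\frac12K_0\leq\norm{(x_n)}_{p,q}\leq2K_0$.
\end{lemma}

\begin{proof}
For any $(y_n)$ we have
$$
\sum_n\tau(x_ng_n)=\sum_n\tau\bigl((x_n-y_n)g_n\bigr)+\sum_n\tau\bigl((y_n-y_{n-1})G_n\bigr).
$$
The first inequality follows from (\ref{2Pair}) and from (\ref{2Def}) applied with $\e^{1/q}$.

For the second one, consider selfadjoint sequences indexed by $0\leq n\leq N$. Let $\mathcal A_p$ be the set of $(z_n)$ with $\pm z_n\leq a$ for some $a$ with $\norm{a}_p\leq1$. Let $\mathcal B_p$ be the set of $(z_n)$ with $\pm z_n\leq c_n$ for some $c_n$ with $\norm{\sum c_n}_p\leq1$. Both are convex, symmetric and weakly compact.

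The sets $\mathcal A_p$ and $\mathcal B_r$ are polar to each other. Indeed $\mathcal A_p\subset\mathcal B_r^\circ$ by (\ref{2Pair}). If $z\notin\mathcal A_p$, we separate the set $\{(a-z_n,a+z_n)_n:a=a^*,\ \norm{a}_p\leq1\}$ from the positive cone. This gives $g_n^\pm\geq0$ with $\norm{\sum(g_n^++g_n^-)}_r<\sum\tau(z_n(g_n^+-g_n^-))$, so that $z\notin\mathcal B_r^\circ$.

Fix $0<\delta\leq1$ and let $\mathcal C=\delta\mathcal A_p+\delta^{1-q}\{y:(y_n-y_{n-1})\in\mathcal B_p\}$. If $g\in\mathcal C^\circ$, then $\delta g\in\mathcal B_r$ and $\delta^{1-q}G\in\mathcal A_r$. Thus $\delta g/2$ is a $\delta^q$-test, whence $\vert\sum\tau(x_ng_n)\vert\leq2K_0$. By the bipolar theorem, $(x_n)_{n\leq N}\in2K_0\,\mathcal C$. Taking weak limits as $N\to\infty$ gives (\ref{2Def}) with $\e=\delta$.
\end{proof}

Note that $K_0$ does not increase when we pass to a subsequence. It is at most doubled when a finite sequence is reversed.

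Any $\e$-test can be written $g_n=u^{1/2}h_nu^{1/2}$, with selfadjoint $h_n,f_n\in M$ supported by the support of $u$ and
\begin{equation}\label{2Factor}
\pm h_n\leq f_n,\qquad\sum_nf_n\leq1,\qquad\pm\sum_{k\geq n}h_k\leq\e.
\end{equation}
Conversely, (\ref{2Factor}) implies that $(wh_nw^*)$ is an $\e$-test in $L^r$ whenever $\norm{w}_{2r}\leq1$. Let $\S$ be the selfadjoint part of $L^1\cap M$. Taking $w=u^{1/2}1_{[1/N,N]}(u)$, we see that it suffices in Lemma \ref{2Duality} to consider tests with $g_n,e_n,u\in\S$. We do so in Sections 3 to 5.

\begin{lemma}\label{2Inter}
Let $S_n$ be maps acting on all $L^p$, $1<p<\infty$, and preserving selfadjointness. Assume that for any such $p$ and any $x\in L^p$, we have $\pm S_n(x)\leq a$ for some $a$ with $\norm{a}_p\lesssim\norm{x}_p$. Assume also that $\norm{(S_nx)}_{2,q}\lesssim\norm{x}_2$ for any $q>2$. Then $\norm{(S_nx)}_{p,q}\lesssim\norm{x}_p$ whenever $q>\max\{p,p'\}$.
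\end{lemma}

\begin{proof}
Given $(h_n)$ satisfying (\ref{2Factor}), set $\Lambda(x,v,w)=\sum_n\tau(S_n(x)vh_nw)$. For $q_0>2$ and $1<p_1<\infty$, the assumptions bound $\Lambda(x,w,w^*)$. By polarization,
$$
\vert\Lambda(x,v,w)\vert\lesssim\e^{1/q_0}\norm{x}_2\norm{v}_4\norm{w}_4,\qquad
\vert\Lambda(x,v,w)\vert\lesssim\norm{x}_{p_1}\norm{v}_{2p_1'}\norm{w}_{2p_1'}.
$$
If $\frac1p=\frac{1-\theta}2+\frac\theta{p_1}$, trilinear complex interpolation bounds $\Lambda$ on $L^p\times L^{2r}\times L^{2r}$ by a multiple of $\e^{(1-\theta)/q_0}$. Let $q_0\to2$, and let $p_1\to1$ if $p<2$, or $p_1\to\infty$ if $p>2$. The exponent then tends to $1/\max\{p,p'\}$. We conclude with Lemma \ref{2Duality}, taking $v=w=u^{1/2}$.
\end{proof}

\section{Square functions on $L^r(M)$.}
In this section $p\geq2$, so that $1<r\leq2$. We let $(\sigma_k)$ be independent random signs. For $r<2$, set $\kappa=\pi^{-1}\sin((r-1)\pi)$. For positive $b\in L^r$ and $y\in\S$, define
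$$
H_b(y)=\kappa\int_0^\infty\bignorm{(t+b)^{-1/2}\,y\,(t+b)^{-1/2}}_2^2\ t^{r-1}\,dt.
$$
For $r=2$, set $H_b(y)=\norm{y}_2^2$. Thus $H_b$ is a quadratic form with values in $[0,\infty]$.

\begin{lemma}\label{3Form}
Let $b,c\in L^r$ be positive.
\begin{enumerate}
\item For any finite family $(y_k)$ in $\S$,
$$
\Edb\Bignorm{\sum_k\sigma_ky_k}_r^2\lesssim\norm{b}_r^{2-r}\sum_kH_b(y_k).
$$
\item If $Y,Y'\in\S$ lie between $0$ and $b$, then
$$
\tau(Y'^r)-\tau(Y^r)-r\tau\bigl(Y^{r-1}(Y'-Y)\bigr)\geq\tfrac r2\,H_b(Y'-Y).
$$
\item If $y\in\S$ satisfies $\pm y\leq b$ and $\pm y\leq c$, then $H_b(y)\leq\tau(b^{r-1}c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $r=2$ is immediate, so let $r<2$. We use the formula
\begin{equation}\label{3Power}
\lambda^{r-1}=\kappa\int_0^\infty\frac{\lambda}{t+\lambda}\,t^{r-2}\,dt,\qquad\lambda\geq0.
\end{equation}

(1) Let $L$ and $R$ be the left and right multiplications by $b$ on $L^2$. These are commuting positive operators. By (\ref{3Power}), $H_b$ is the form of $\phi(L,R)$, where
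$$
\phi(\lambda,\mu)=\frac{\lambda^{r-1}-\mu^{r-1}}{\lambda-\mu}\geq\frac{r-1}{\lambda^{2-r}+\mu^{2-r}}.
$$
For $y,v\in\S$, the Cauchy-Schwarz and H\"older inequalities give
$$
\tau(yv)^2\leq\tfrac2{r-1}\,H_b(y)\,\tau(b^{2-r}v^2)\leq\tfrac2{r-1}\,H_b(y)\,\norm{b}_r^{2-r}\norm{v}_p^2.
$$
Hence $\norm{y}_r^2\lesssim\norm{b}_r^{2-r}H_b(y)$. Apply this to $y=\sum\sigma_ky_k$ and average over the signs.

(2) Let $d=Y'-Y$ and $Y_\theta=Y+\theta d$ for $0\leq\theta\leq1$. By (\ref{3Power}) and the resolvent identity,
$$
\tau\bigl((Y_\theta^{r-1}-Y^{r-1})d\bigr)=\theta\kappa\int_0^\infty\tau\bigl((t+Y)^{-1}d\,(t+Y_\theta)^{-1}d\bigr)\,t^{r-1}\,dt.
$$
Both resolvents dominate $(t+b)^{-1}$, so this is at least $\theta H_b(d)$. Since the derivative of $\tau(Y_\theta^r)$ is $r\tau(Y_\theta^{r-1}d)$, it remains to integrate over $\theta$.

(3) We have $\pm(t+b)^{-1}y(t+b)^{-1}\leq b(t+b)^{-2}$. By (\ref{2Pair}), the squared norm in the definition of $H_b(y)$ is at most $\tau(cb(t+b)^{-2})$. Integration gives the bound $(r-1)\tau(cb^{r-1})$.
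\end{proof}

We will combine (1) with the following observation. If $\norm{\sum_k\pm x_k}_p\lesssim1$ for all choices of signs, then
\begin{equation}\label{3Pairing}
\Bigl\vert\sum_k\tau(x_ky_k)\Bigr\vert=\Bigl\vert\Edb\,\tau\Bigl(\sum_k\sigma_kx_k\sum_l\sigma_ly_l\Bigr)\Bigr\vert\lesssim\Bigl(\Edb\Bignorm{\sum_k\sigma_ky_k}_r^2\Bigr)^{1/2}.
\end{equation}

\begin{proposition}\label{3Main}
Let $(U_k)_{k\geq0}$ be positive absolute contractions such that
\begin{equation}\label{3Firm}
\tau\bigl((Y-U_kY)(U_kY)^{r-1}\bigr)\geq0,\qquad0\leq Y\in\S.
\end{equation}
Set $P_0=I$ and $P_{k+1}=U_kP_k$, and assume that $\{P_k:k\geq0\}$ is dominated. Then any $\e$-test satisfies
$$
\Edb\Bignorm{\sum_k\sigma_k(P_k-P_{k+1})G_k}_r^2\lesssim\e.
$$
\end{proposition}

\begin{proof}
Choose $b$ with $\norm{b}_r\lesssim\e$ and $2\e P_k(u)\leq b$ for all $k$. Set
$$
Z_k=\e u+G_k,\qquad Y_k=P_k(Z_k).
$$
Since $0\leq Z_k\leq2\e u$, both $Y_k$ and $U_kY_k=P_{k+1}(Z_k)$ lie between $0$ and $b$. By (\ref{3Firm}) and Lemma \ref{3Form} (2),
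$$
\tfrac r2\,H_b\bigl((P_k-P_{k+1})Z_k\bigr)\leq\tau(Y_k^r)-\tau\bigl((U_kY_k)^r\bigr).
$$
Next, $Y_{k+1}=U_kY_k-P_{k+1}(g_k)$, and $Y_{k+1}^{r-1}\leq b^{r-1}$ by operator monotonicity. So convexity and (\ref{2Pair}) yield
$$
\tau(Y_{k+1}^r)-\tau\bigl((U_kY_k)^r\bigr)\leq-r\tau\bigl(Y_{k+1}^{r-1}P_{k+1}(g_k)\bigr)\leq r\tau\bigl(b^{r-1}P_{k+1}(e_k)\bigr).
$$
Summing over $k$ and using (\ref{2Dual}), we obtain
$$
\tfrac r2\sum_kH_b\bigl((P_k-P_{k+1})Z_k\bigr)\leq\tau(Y_0^r)+r\norm{b}_r^{r-1}\Bignorm{\sum_kP_{k+1}(e_k)}_r\lesssim\e^{r-1}.
$$
The same estimate holds for the zero test, that is, with $\e u$ in place of $Z_k$. Subtracting, we get $\sum_kH_b((P_k-P_{k+1})G_k)\lesssim\e^{r-1}$. Lemma \ref{3Form} (1) now gives the bound $\e^{2-r}\e^{r-1}=\e$.
\end{proof}

\section{Variational theorems for martingales.}
Let $(\E_n)_{n\geq0}$ be the trace preserving conditional expectations of an increasing or decreasing filtration of $M$.

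\begin{theorem}\label{4Main}
Assume that either $2\leq p<\infty$ and $q=2$, or $1<p<2$ and $q>p'$. Then
\begin{equation}\label{4Lep}
\bignorm{(\E_n(x))_{n\geq0}}_{p,q}\leq C_{p,q}\norm{x}_p,\qquad x\in L^p(M).
\end{equation}
No such estimate holds, for all filtrations, if $q<\max\{2,p'\}$.
\end{theorem}

\begin{proof}
Let $p\geq2$. By Lemma \ref{2Duality} it suffices to show that $\norm{\sum_n\E_n(g_n)}_r\lesssim\e^{1/2}$ for any $\e$-test. Tests are finitely supported and can be reversed, so we may assume that the filtration is decreasing. Take $U_k=\E_k$. Then $P_{k+1}=\E_k$, equality holds in (\ref{3Firm}), and the $P_k$ are dominated by (M1). Summation by parts gives
$$
\sum_k\E_k(g_k)=G_0-\sum_k(P_k-P_{k+1})G_k.
$$
We have $\norm{G_0}_r\leq\e$. The terms of the last sum are martingale differences, hence they are unconditional in $L^r$ \cite{PX2}. By Proposition \ref{3Main}, that sum has norm $\lesssim\e^{1/2}$. This proves (\ref{4Lep}) for $p\geq2$. The case $p<2$ follows from Lemma \ref{2Inter} and (M1).

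We turn to optimality. Let $x_n=d_1+\cdots+d_n$ be a martingale of length $N$ with $x_0=0$, and assume (\ref{2Def}). If $\pm d_k\leq b$ and $\pm d_k\leq b_k$ for all $k$, then (\ref{2Pair}) gives
\begin{equation}\label{4Lower}
\sum_k\tau(d_k^2)=\sum_k\tau\bigl(d_k(x_k-x_{k-1})\bigr)\leq K\e^{1-q}\norm{b}_r+2K\e\Bignorm{\sum_kb_k}_r.
\end{equation}
For $d_k=\sigma_k$ and $\e=N^{-1/q}$, this gives $K\gtrsim N^{1/q}$. Since $\norm{x_N}_p\lesssim N^{1/2}$, (\ref{4Lep}) forces $q\geq2$.

Now take $d_k=\sigma_k\otimes(E_{0k}+E_{k0})$, where $(E_{ij})_{0\leq i,j\leq N}$ are the matrix units with the usual trace. Then $\norm{x_N}_p=2^{1/p}N^{1/2}$, and $\pm d_k\leq tE_{00}+t^{-1}E_{kk}$ for any $t>0$. The choice $t=N^{1/(2r)}$ provides $b$ with $\norm{b}_r\leq2N^{1/(2r)}$. The choice $t=N^{1/(2r)-1/2}$ provides $b_k$ with $\norm{\sum b_k}_r\leq2N^{1/2+1/(2r)}$. With $\e=N^{-1/(2q)}$, (\ref{4Lower}) gives $K\gtrsim N^{1/2+1/(2q)-1/(2r)}$. Hence (\ref{4Lep}) forces $q\geq r$.
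\end{proof}

The last obstruction disappears after compression by a large projection.

\begin{corollary}
Assume that the filtration is increasing. Let $q>2$, let $x\in L^1(M)$ and set $x_n=\E_n(x)$. For any $t>0$ there is a projection $e\in M$ with $\tau(1-e)\leq C_q\norm{x}_1/t$ such that
$$
\Bignorm{\sum_i\lambda_i\,e(x_{n_i}-x_{n_{i-1}})e}_\infty\leq t
$$
for all finite sequences $n_0<n_1<\cdots$ and all real $\lambda_i$ with $\sum_i\vert\lambda_i\vert^{q'}\leq1$.
\end{corollary}

\begin{proof}
The Gundy decomposition of \cite{PR}, after taking real parts, provides a projection $e_0$ and selfadjoint martingales $\alpha,\beta$ such that $e_0x_ne_0=e_0(\alpha_n+\beta_n)e_0$ and
$$
t\,\tau(1-e_0)+t^{-1}\sup_n\norm{\alpha_n}_2^2+\sum_n\norm{\beta_n-\beta_{n-1}}_1\lesssim\norm{x}_1.
$$
By Theorem \ref{4Main} and Proposition \ref{2Var}, $\alpha$ satisfies (\ref{1Var}) with a majorant $a$ such that $\norm{a}_2^2\lesssim t\norm{x}_1$. Clearly $\beta$ satisfies it with the majorant $c=\sum_n\vert\beta_n-\beta_{n-1}\vert$. Take $e=e_0\wedge1_{[0,t/2]}(a)\wedge1_{[0,t/2]}(c)$ and apply Chebyshev's inequality.
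\end{proof}

\section{Variational theorems for absolute contractions.}
Let $\Sigma_\theta=\{z\neq0:\vert\arg z\vert<\theta\}$. Recall that $A$ has a bounded $H^\infty(\Sigma_\theta)$ functional calculus if $\norm{\varphi(A)}\lesssim\sup_{\Sigma_\theta}\vert\varphi\vert$ for all bounded analytic functions $\varphi$ on $\Sigma_\theta$ with polynomial decay at $0$ and $\infty$.

\begin{theorem}\label{5Main}
Let $T$ be a positive absolute contraction on $M$, let $1<p<\infty$ and let $q>\max\{p,p'\}$.
\begin{enumerate}
\item We have $\bignorm{(M_n(T)x)_{n\geq0}}_{p,q}\leq C_{p,q}\norm{x}_p$.
\item If $T$ is analytic, then for any integer $m\geq0$,
$$
\bignorm{\bigl((n+1)^mT^n(T-I)^m(x)\bigr)_{n\geq0}}_{p,q}\lesssim\norm{x}_p.
$$
\item If $p\geq2$ and $I-T$ has a bounded $H^\infty(\Sigma_\theta)$ functional calculus on $L^p(M)$ for some $\theta<\pi$, then (1) and (2) hold for all $q>2$, with constants depending also on $T$.
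\end{enumerate}
\end{theorem}

For $p=2$, the assumption of (3) always holds with an absolute constant, by von Neumann's inequality. Hence (1) and (2) follow from (3), Lemma \ref{2Inter}, (M2) and (M3). We now prove (3). We fix $p\geq2$ and $x$ with $\norm{x}_p\leq1$, and we write $A=I-T$ and $M_n=M_n(T)$. Set
$$
R_t=(I+tA)^{-1},\qquad P_j=R_1R_2R_4\cdots R_{2^{j-1}},\qquad\Delta_j=P_j-P_{j+1}=2^jAP_{j+1},
$$
with $P_0=I$. We also use the dyadic blocks $I_k=\{n:2^k\leq n+1<2^{k+1}\}$, $k\geq0$.

\begin{lemma}\label{5Tools}
\begin{enumerate}
\item The set $\{P_j:j\geq0\}$ is dominated, and the operators $U_j=R_{2^j}^*$ satisfy (\ref{3Firm}).
\item For $n\in I_k$, the operator $N_{n,j}=(M_n-1_{k<j}I)\Delta_j$ has norm at most $16\cdot2^{-\vert j-k\vert}$ on $L^p$.
\item Let $F_j=3P_j^2-2P_j^3$. There are selfadjoint $x_j\in L^p$ with $(F_j-F_{j+1})x=\Delta_j(x_j)$, such that all finite sums $\sum_j\pm x_j$ have norm $\lesssim1$ and $\sum_j\norm{x_j}_p^p\lesssim1$.
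\end{enumerate}
\end{lemma}

\begin{proof}
(1) The coefficients of $R_t=\sum_nt^n(1+t)^{-n-1}T^n$ decrease and have sum $1$. So $R_t$ is a convex combination of the $M_n$, and the $R_t$ are dominated by (M2). Further $P_j=\int_0^\infty e^{-sA}\nu_j(s)\,ds$, where $\nu_j$ is the convolution of the exponential densities of means $1,2,\ldots,2^{j-1}$. With $t=2^{j-1}$,
$$
\nu_j(s)\leq t^{-1}e^{-s/t}\prod_{l\geq1}(1-2^{-l})^{-1}\leq4t^{-1}e^{-s/t}.
$$
Since $e^{-sA}$ is positive, so is $4R_t-P_j$, and the $P_j$ are dominated. If $y=U_jY$ with $Y\geq0$, then $Y-y=2^j(y-T^*y)$. Moreover $\tau(T^*(y)y^{r-1})\leq\norm{y}_r^r$ by H\"older's inequality. This gives (\ref{3Firm}).

(2) From $\norm{AR_t}\leq2/t$ we get $\norm{A\Delta_j}\leq8\cdot2^{-j}$. Hence $\norm{(M_n-I)\Delta_j}\leq n\norm{A\Delta_j}\leq8n2^{-j}$. Also $AM_n=(I-T^{n+1})/(n+1)$, so $\norm{M_n\Delta_j}\leq2^{j+1}/(n+1)$.

(3) We have $F_j-F_{j+1}=\Delta_jD_j$, where
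$$
D_j=(2P_j+P_{j+1})(I-P_j)+(P_j+2P_{j+1})(I-P_{j+1}).
$$
Set $x_j=D_j(x)$. Write $P_j=\pi_j(A)$ and $D_j=\delta_j(A)$, with $\pi_j(z)=\prod_{l<j}(1+2^lz)^{-1}$. For $w\in\Sigma_\theta$ we have $\vert1+w\vert^{-1}\leq1+C\vert w\vert$, and $\vert1+w\vert^{-1}\leq1$ if $\vert w\vert\geq2$. So the $\pi_j$ are uniformly bounded on $\Sigma_\theta$. It follows that $\vert\pi_j(z)\vert\lesssim(2^j\vert z\vert)^{-1}$ for $j\geq1$, and that $1-\pi_j=\sum_{l<j}2^lz\pi_{l+1}$ is $O(2^j\vert z\vert)$. Thus
$$
\vert\delta_j(z)\vert\lesssim\min\{2^j\vert z\vert,(2^j\vert z\vert)^{-1}\},\qquad j\geq1.
$$
Since $D_0$ is bounded, the functional calculus bounds all sums $\sum_j\pm x_j$. The last estimate follows because $L^p$ has cotype $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{5Main} (3) for the averages]
Let $(g_n)$ be an $\e$-test. By Lemma \ref{2Duality} it suffices to show that
\begin{equation}\label{5Goal}
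\Bigl\vert\sum_n\tau(M_n(x)g_n)\Bigr\vert\lesssim\e^{1/2}\log(2/\e).
\end{equation}
Write $x=F_J(x)+\sum_{j<J}\Delta_j(x_j)$. As $\norm{AF_J}\to0$, we have $\norm{(M_n-I)F_J}\to0$ for each $n$ when $J\to\infty$. For $n\in I_k$, we have $M_n\Delta_j=\Delta_j-1_{k\geq j}\Delta_j+N_{n,j}$. Therefore
\begin{equation}\label{5Split}
\sum_n\tau(M_n(x)g_n)=\tau(xG_0)-\sum_{j<J}\tau\bigl(x_j\Delta_j^*(G_{2^j-1})\bigr)+\sum_{i\in\mathbb Z}\Lambda_i+o(1),
\end{equation}
where, with $I_k=\emptyset$ for $k<0$,
$$
\Lambda_i=\sum_{j<J}\ \sum_{n\in I_{j+i}}\tau\bigl(N_{n,j}(x_j)g_n\bigr).
$$
The first term of (\ref{5Split}) is at most $\e$. The block sums $\bigl(\sum_{n\in I_k}g_n\bigr)_k$ form an $\e$-test whose tails are the $G_{2^j-1}$. So for large $J$, the second term is $O(\e^{1/2})$ by Proposition \ref{3Main} and (\ref{3Pairing}). We claim that, uniformly in $J$,
\begin{equation}\label{5Two}
\vert\Lambda_i\vert\lesssim\e^{1/2}\qquad\hbox{and}\qquad\vert\Lambda_i\vert\lesssim2^{-\vert i\vert/2}.
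\end{equation}
Summing the smaller of these two bounds over $i$ will give (\ref{5Goal}).

For the first bound, write $\Lambda_i=\sum_j\tau(x_jy_j)$ with
$$
y_j=\Delta_j^*\sum_{n\in I_{j+i}}(M_n^*-1_{i<0}I)g_n.
$$
Then $\pm y_j\leq c_j$, where $c_j=(P_j^*+P_{j+1}^*)\sum_{n\in I_{j+i}}(M_n^*+I)e_n$. Two applications of (\ref{2Dual}) give $\norm{\sum_jc_j}_r\lesssim1$.

We also need a small common majorant of the $y_j$. Choose $b_0$ with $\norm{b_0}_r\lesssim1$ and $M_n^*(u)\leq b_0$ for all $n$. If $I_k=[l,l']$, summation by parts gives
$$
\sum_{n\in I_k}M_n^*g_n=M_l^*G_l-M_{l'}^*G_{l'+1}+\sum_{l<n\leq l'}\frac{T^{*n}-M_{n-1}^*}{n+1}\,G_n.
$$
We have $\sum_{l<n\leq l'}T^{*n}(u)/(n+1)\leq2M_{l'}^*(u)$ and $\sum_{l<n\leq l'}1/(n+1)\leq1$. Hence $\pm\sum_{n\in I_k}M_n^*g_n\leq5\e b_0$. Also $\pm\sum_{n\in I_k}g_n\leq2\e b_0$. Since the $P_j$ are dominated, there is $b$ with $\norm{b}_r\lesssim\e$ and $\pm y_j\leq b$ for all $j$. By Lemma \ref{3Form} (3),
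$$
\sum_jH_b(y_j)\leq\tau\Bigl(b^{r-1}\sum_jc_j\Bigr)\lesssim\e^{r-1}.
$$
Then Lemma \ref{3Form} (1) and (\ref{3Pairing}) give $\vert\Lambda_i\vert\lesssim\e^{1/2}$.

For the second bound, let $k=j+i$. Split $I_k$ into at most $2^{\vert i\vert}$ intervals $Q$ of cardinality $\max\{1,2^{k-\vert i\vert}\}$. Let $n_Q$ be the first element of $Q$ and set
$$
a_{j,Q}=\vert N_{n_Q,j}(x_j)\vert+\sum_{n,n+1\in Q}\vert(M_{n+1}-M_n)\Delta_j(x_j)\vert.
$$
Then $\pm N_{n,j}(x_j)\leq a_{j,Q}$ for all $n\in Q$. Since $\norm{M_{n+1}-M_n}\leq2^{1-k}$ on $I_k$, Lemma \ref{5Tools} (2) gives $\norm{a_{j,Q}}_p\lesssim2^{-\vert i\vert}\norm{x_j}_p$. By operator monotonicity, $a=(\sum_{j,Q}a_{j,Q}^p)^{1/p}$ dominates each $a_{j,Q}$. So by (\ref{2Pair}),
$$
\vert\Lambda_i\vert\leq\tau(au)\leq\norm{a}_p\lesssim2^{\vert i\vert/p-\vert i\vert}\Bigl(\sum_j\norm{x_j}_p^p\Bigr)^{1/p}\lesssim2^{-\vert i\vert/2}.
$$
This proves (\ref{5Two}).
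\end{proof}

\begin{proof}[Proof of Theorem \ref{5Main} (3) for the powers]
Assume that $T$ is analytic. By \cite[Cor. 5.6]{LX1}, $(e^{-tA})_{t\geq0}$ is an $R$-bounded analytic semigroup on $L^p$. So the angle of the functional calculus of $A$ can be taken $<\pi/2$, by \cite[Prop. 5.1]{KW}. According to \cite[Prop. 4.1]{LM}, there is then $C\geq1$ such that
\begin{equation}\label{5Stolz}
\norm{\varphi(T)}\lesssim\sup\bigl\{\vert\varphi(z)\vert:\vert1-z\vert\leq C(1-\vert z\vert)\bigr\}
\end{equation}
for all polynomials $\varphi$.

Let $B_n=(n+1)^mT^n(T-I)^m$. If $m\geq1$, set $S_n=B_n$ and $W_j=(j+1)B_j-jB_{j-1}$. If $m=0$, set $S_n=T^n-M_n$ and $W_j=j(T^j-T^{j-1})$. In both cases
$$
S_n=\frac1{n+1}\sum_{j=0}^nW_j.
$$
As the averages have been treated, it suffices to show that $\vert\sum_n\tau(S_n(x)g_n)\vert\lesssim\e^{1/2}$ for any $\e$-test.

Write $W_j=w_j(T)$ and $\rho=(j+1)\vert1-z\vert$. On the region in (\ref{5Stolz}) we have $\vert z\vert\leq e^{-\vert1-z\vert/C}$, hence $\vert w_j(z)\vert\lesssim\rho(1+\rho)^me^{-\rho/C}$. Consequently
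\begin{equation}\label{5Select}
\Bignorm{\sum_k\pm W_{j_k}(x)}_p\lesssim1\qquad\hbox{for any choice of }j_k\in I_k.
\end{equation}
Next we have
\begin{equation}\label{5Hardy}
\sum_n\tau(S_n(x)g_n)=\sum_j\frac{\tau(W_j(x)y_j)}{j+1},\qquad\hbox{where}\quad y_j=\sum_{n\geq j}\frac{j+1}{n+1}\,g_n.
\end{equation}
Summation by parts shows that $\pm y_j\leq b$, with $b=2\e u$. Also $\pm y_j\leq c_j$, where $c_j=\sum_{n\geq j}\frac{j+1}{n+1}e_n$, and $\sum_jc_j/(j+1)=\sum_ne_n\leq u$. By Lemma \ref{3Form} (3),
$$
\sum_j\frac{H_b(y_j)}{j+1}\leq\tau(b^{r-1}u)\lesssim\e^{r-1}.
$$
Choose $j_k$ uniformly at random in $I_k$, and set $\gamma_k=2^k/(j_k+1)\leq1$. The right-hand side of (\ref{5Hardy}) is the mean of $\sum_k\tau(W_{j_k}(x)\gamma_ky_{j_k})$. By (\ref{5Select}), (\ref{3Pairing}) and Lemma \ref{3Form} (1), the square of this sum is $\lesssim\e^{2-r}\sum_k\gamma_kH_b(y_{j_k})$. The mean of the latter expression is $\e^{2-r}\sum_jH_b(y_j)/(j+1)\lesssim\e$, which completes the proof.
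\end{proof}

\begin{corollary}
Let $(T_t)_{t\geq0}$ be a semigroup of positive absolute contractions, strongly continuous on each $L^p(M)$, $1<p<\infty$. Let $q>\max\{p,p'\}$. Then
$$
\Bignorm{\Bigl(\frac1{t_n}\int_0^{t_n}T_t(x)\,dt\Bigr)_n}_{p,q}\lesssim\norm{x}_p,
$$
uniformly over all sequences $0<t_0<t_1<\cdots$. If the semigroup is bounded analytic on $L^2(M)$, the same holds for $\bigl(t_n^m\,\partial_t^mT_t(x)\vert_{t=t_n}\bigr)_n$, for any $m\geq0$.
\end{corollary}

\begin{proof}
By Lemma \ref{2Duality} we may consider finitely many $t_n$ and pass to norm limits. For the averages, apply Theorem \ref{5Main} (1) to $T_h$ along the indices $\lfloor t_n/h\rfloor$, and let $h\to0$.

In the analytic case, the negative generator has a bounded $H^\infty(\Sigma_\theta)$ functional calculus on $L^2$ for some $\theta<\pi/2$; see the proof of \cite[Prop. 5.3]{LX1}. The maps $z\mapsto e^{-hz}$ send $\Sigma_\theta$ into one region of the form in (\ref{5Stolz}). So (\ref{5Stolz}) holds for $T_h$ on $L^2$, uniformly in $h$, and the same limit gives the result for $p=2$. Then apply Lemma \ref{2Inter}, together with the maximal theorem \cite[Thm. 5.5]{LX1}.
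\end{proof}

\begin{remark}
(a) The assumption of Theorem \ref{5Main} (3) holds for all $p$ when $T$ is a trace preserving automorphism, or when its powers dilate to those of such an automorphism. Indeed, transference reduces it to the shift on $\ell^p(\mathbb Z;X)$ for a UMD space $X$, where it follows from the Marcinkiewicz multiplier theorem. Selfadjoint Markov Schur and Fourier multipliers have such dilations \cite{Ri}.

(b) The estimates of Theorem \ref{5Main} for the averages and the powers fail in general if $q<\max\{2,p'\}$. Consider one of the martingales of length $N$ used in the proof of Theorem \ref{4Main}. Set $\E_{-1}=0$ and $T=\sum_kt_k(\E_k-\E_{k-1})$, with $1=t_0>t_1>\cdots>t_N>0$. This is a positive absolute contraction, and it is a positive selfadjoint operator on $L^2$. If the ratios $(1-t_{k+1})/(1-t_k)$ are large enough, then suitable subsequences of $(T^n)$ and of $(M_n(T))$ are as close as we wish to $\E_{N-1},\ldots,\E_0$. A direct sum over $N$ gives a single analytic operator for which both estimates fail.
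\end{remark}

\section{Converse theorems.}
Let $S$ be a contraction on a Banach space. Let $Z(S)$ be the set of all $\zeta$ in the unit circle $\Tdb$ for which there are integers $k_j\geq1$ and unit vectors $x_j$ with $\norm{S^{k_j}x_j-\zeta x_j}\to0$. This set contains $\sigma(S)\cap\Tdb$. The next lemma is in the spirit of the Beurling-Kato criteria for analyticity; see \cite{BGT}.

\begin{lemma}\label{6Kato}
If $S$ is not analytic, then either $\sigma(S)\cap\Tdb\not\subset\{1\}$ or $Z(S)=\Tdb$.
\end{lemma}

\begin{proof}
Analyticity is equivalent to the boundedness of $(\lambda-1)(\lambda-S)^{-1}$ for $\vert\lambda\vert>1$ (see \cite[Section 2]{LX1}). So there are unit vectors $x_j$ and a bounded sequence $(\lambda_j)$ with $\vert\lambda_j\vert>1$ and $\norm{Sx_j-\lambda_jx_j}=o(\vert\lambda_j-1\vert)$. The left-hand side is at least $\vert\lambda_j\vert-1$. Writing $\lambda_j=\vert\lambda_j\vert e^{i\theta_j}$ with $\vert\theta_j\vert\leq\pi$, we deduce that $\theta_j\neq0$ for large $j$ and
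$$
\norm{Sx_j-e^{i\theta_j}x_j}=o(\vert\theta_j\vert).
$$
We may assume that $\theta_j\to\theta$. If $\theta\neq0$, then $e^{i\theta}\in\sigma(S)$. If $\theta=0$, any $\zeta\in\Tdb$ is the limit of a sequence $e^{ik_j\theta_j}$ with $k_j\theta_j$ bounded, and then $\norm{S^{k_j}x_j-\zeta x_j}\to0$.
\end{proof}

\begin{theorem}\label{6Main}
Let $1<p<\infty$.
\begin{enumerate}
\item A positive absolute contraction $T$ on $M$ is analytic if and only if, for some finite $q$, it satisfies $\norm{(T^n(x))}_{p,q}\lesssim\norm{x}_p$.
\item A positive contraction $T$ on a commutative space $L^p(\Omega)$ satisfies (\ref{1Max}) if and only if $T^d$ is analytic for some integer $d\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) One implication is Theorem \ref{5Main} (2). Assume the estimate and let $s>q$. By Proposition \ref{2Var} and linearity, $V_s(\tau(T^n(x)w))\lesssim\norm{x}_p\norm{w}_r$ for all, not necessarily selfadjoint, $x$ and $w$. Let $\zeta\in Z(T)$, with $k_j$ and $x_j$ as above. Choose unit vectors $w_j\in L^r$ with $\tau(x_jw_j)=1$. Then $\tau(T^{nk_j}(x_j)w_j)\to\zeta^n$ for each $n$. Thus $N^{1/s}\vert1-\zeta\vert\lesssim1$ for all $N$, so $\zeta=1$. By Lemma \ref{6Kato}, $T$ is analytic.

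(2) If $T^d$ is analytic, apply \cite[Thm. 4.1]{LX1} to $T^d$ and to the vectors $x,Tx,\ldots,T^{d-1}x$.

Conversely, assume (\ref{1Max}) with a constant $C$, and let $\zeta\in Z(T)$. We show that $\zeta$ is a root of unity of order at most $2C^p$. An ultraproduct of the corresponding $T^{k_j}$ is a positive contraction $U$ on an $L^p$-space. It satisfies (\ref{1Max}) with the same constant, and $Ux=\zeta x$ for some unit vector $x$. Since $\vert x\vert\leq U\vert x\vert$ and $U$ is a contraction, $U\vert x\vert=\vert x\vert$.

Hence $\Gamma(h)=U(h\vert x\vert)/\vert x\vert$ defines a unital positive map on $L^\infty(\{x\neq0\})$. The unimodular function $\psi=x/\vert x\vert$ satisfies $\Gamma(\psi)=\zeta\psi$, so it lies in the multiplicative domain of $\Gamma$. It follows that
$$
U^n\bigl(h(\psi)\vert x\vert\bigr)=h(\zeta^n\psi)\vert x\vert,\qquad h\in C(\Tdb),\ n\geq0.
$$
Suppose that the order of $\zeta$, finite or not, is at least $N$. Choose a continuous $0\leq h\leq1$ which has mean at most $2/N$ and equals $1$ on a closed arc of length $2\pi/N$. Averaging over rotations, we may arrange that $\norm{h(\psi)x}_p^p\leq2/N$. Every orbit of the rotation by $\zeta$ meets the arc, so $\sup_nh(\zeta^n\psi)=1$. Then (\ref{1Max}) gives $1\leq2C^p/N$, as claimed.

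Let $d=\lfloor2C^p\rfloor!$. By the spectral mapping theorem, $\sigma(T^d)\cap\Tdb\subset\{1\}$. Moreover $Z(T^d)\subset Z(T)$ is finite. By Lemma \ref{6Kato}, $T^d$ is analytic.
\end{proof}

\begin{remark}
Commutativity is essential in (2). Let $T$ be the conjugation by ${\rm diag}(1,\zeta)$ on $2\times2$ matrices, where $\zeta\in\Tdb$ is not a root of unity. For $x\geq0$, every $T^n(x)$ is dominated by twice the diagonal of $x$. Yet no power of $T$ is analytic. On noncommutative $L^p$-spaces it is thus the variational inequality, rather than the maximal one, which detects analyticity.
\end{remark}

\end{document}
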